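\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ncm}{\mathrm{non\text{-}CM}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Nrd}{Nrd}
\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
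\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{rmk}[Theorem]{Remark}

\begin{document}
\title{Perfectly semistable models for Lubin-Tate spaces\\ of arbitrary height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In height two and odd residue characteristic, Weinstein constructed semistable models for the non-CM locus of the Lubin-Tate tower whose transition maps are finite and eventually purely inseparable. We prove a version of this theorem in every height and every residue characteristic. After one \'etale covering, chosen once for all levels, a quasi-compact part of the non-CM locus has a tower of models whose limit tilts to the perfection of a semistable formal scheme. Over such a part, only finitely many non-uniruled varieties occur as components of models, up to purely inseparable rational maps.

The main step is to show that the non-CM locus at infinite level is locally \'etale over a perfectoid ball. In height two its tilt is the perfection of a single smooth rigid curve, which governs the semistable models at all levels.
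\end{abstract}

\tableofcontents

\section{Introduction: The Lubin-Tate tower away from its CM points}

Let $K$ be a non-archimedean local field, $\pi$ a uniformizer, and $\FF_q$ its residue field, of characteristic $p$. Let $C$ be a completed algebraic closure of $K$ and let $F=C^\flat$ be its tilt. Fix $n\geq 2$ and a one-dimensional formal $\OO_K$-module of height $n$ over $\overline{\FF}_q$, with endomorphism algebra $D$. Its deformation spaces with Drinfeld level $\pi^m$ structure have rigid generic fibers over $C$, and we write $\MM_m$ for a compatible choice of connected components. Thus $\MM_0$ is an open ball of dimension $n-1$, and $\MM_m\to\MM_0$ is a Galois covering with group $\SL_n(\OO_K/\pi^m)$. We call a point {\em CM} if the corresponding formal module has an endomorphism outside $\OO_K$. The remaining points form an open subspace $\MM_m^{\ncm}$. By a {\em model} we mean an admissible formal model with reduced special fiber.

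For $n=2$ and $q$ odd, Weinstein \cite{W} determined the stable reduction of $\MM_m$ for all $m$. He constructed semistable models of the $\MM_m^{\ncm}$ with finite transition maps. He showed that a tower of components of positive genus is eventually purely inseparable, and that its limit is the perfection of a curve from a short explicit list. For $p=2$, level three is treated by Imai and Tsushima \cite{IT1}. In higher height, Yoshida \cite{Yo} analyzed level one, and the reductions of many special affinoids around CM points have been computed \cite{BW,IT2,On,Ta}. Ivanov and Weinstein \cite{IW} proved that, for basic Rapoport-Zink spaces of EL type, the non-CM locus at infinite level is cohomologically smooth.

We extend the structural part of Weinstein's theorem to all $n$ and $K$. Call a formal $\OO_C$-scheme {\em perfectly semistable} if \'etale locally it is \'etale over
\[ \Spf \OO_C\langle T_0^{1/p^\infty},\dots,T_{n-1}^{1/p^\infty}\rangle\big/\overline{\big((T_0\cdots T_r)^{1/p^k}-a^{1/p^k}:k\geq 0\big)} \]
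for some $r$ and some nonzero $a\in\OO_C$.

\begin{Theorem}\label{main}
Let $n\geq 2$ and $K$ be arbitrary, and fix a prime $\ell\neq p$. Let $U\subset\MM_0^{\ncm}$ be a quasi-compact open subset, with preimage $U_m$ in $\MM_m$.
\begin{enumerate}
\item There are a level $m_0$ and a surjective \'etale map $V\to U_{m_0}$ such that the spaces $V_m=V\times_{U_{m_0}}U_m$, $m\geq m_0$, have models $\hat V_m$ with finite transition maps and with $\varprojlim\hat V_m$ perfectly semistable. Moreover, there is a strictly semistable formal $\OO_F$-scheme $\hat Y$ such that, for every $m\geq m_0$, the special fibers of $\hat V_m$ and $\hat Y$ have the same perfection and the same nearby cycle sheaves $R^i\Psi\FF_\ell$.
\item Take any model of some $U_{m_1}$ and normalize it in each $U_m$, $m\geq m_1$. For large $m$ the transition maps between the special fibers are universal homeomorphisms.
\item There is a finite list of varieties over $\overline{\FF}_q$ with the following property. For every $m$ and every model of $U_m$, each irreducible component of the special fiber either is uniruled or has the same perfected function field as a member of the list. The number of non-uniruled components is bounded independently of $m$ and of the model.
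\end{enumerate}
\end{Theorem}

\begin{rmk}
For a single level, an \'etale covering with semistable reduction exists by theorems of Hartl \cite{Ha} and Temkin \cite{Te}. The covering they provide changes with the level. The point of (1) is that one covering serves for the whole wildly ramified tower.
\end{rmk}

In height two no covering is needed, and the result is global.

\begin{Theorem}\label{heighttwo}
Let $n=2$ and let $K$ be arbitrary. There is a smooth rigid curve $\YY$ over $F$, with an action of $(\GL_2(K)\times D^\times)^{\det=\Nrd}$, whose perfection is equivariantly isomorphic to the tilt of $\varprojlim\MM_m^{\ncm}$. Towers of semistable models of $(\MM_m^{\ncm})_{m\geq 0}$ with finite transition maps exist, and they correspond bijectively to $\SL_2(\OO_K)$-stable semistable models of $\YY$. The limit of such a tower is perfectly semistable, and its tilt is the perfection of the corresponding model of $\YY$.
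\end{Theorem}

For odd $q$, then, the configuration of curves found in \cite{W} is the special fiber of a semistable model of one rigid curve in characteristic $p$. Weinstein's theorem identifies the limit of the special fibers as a perfection; Thm.~\ref{heighttwo} does so for the limit of the formal schemes.

\begin{rmk}
We do not prove the full analogue of \cite{W} for $n\geq 3$. The list in (3) depends on $U$ and is not computed. The models $\hat V_m$ are not claimed to be semistable at finite level. The \'etale covering remains in (1), because we apply \cite{Te} to a smooth affinoid over $F$ in place of a semistable reduction theorem. Finally, the CM points cannot be included in general: for $n=2$ and $q$ odd, components of positive genus accumulate at them \cite{W}, so the bound in (3) fails there.
\end{rmk}

\subsection{Lubin-Tate space at infinite level}

Let $\MM_\infty\sim\varprojlim\MM_m$ be the perfectoid Lubin-Tate space \cite{W,SW}. It is a torsor over $\MM_m$ for the principal congruence subgroup $\Gamma_m\subset\SL_n(\OO_K)$. For a rigid space $Y$ over $F$, let $Y^{\perf}$ be its completed perfection. This has the same topological space and the same \'etale site as $Y$. Both theorems above come from the following one.

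\begin{Theorem}\label{structure}
For all $n$ and $K$, every point of $\MM_\infty^{\ncm}$ has an open neighborhood which is \'etale over the perfectoid ball $\operatorname{Spa}C\langle T_1^{1/p^\infty},\dots,T_{n-1}^{1/p^\infty}\rangle$. Equivalently, the tilt of $\MM_\infty^{\ncm}$ is locally of the form $Y^{\perf}$, with $Y$ a smooth affinoid over $F$. In particular, every non-CM $C$-point has a neighborhood isomorphic to the perfectoid ball.
\end{Theorem}

For Lubin-Tate spaces, this strengthens the cohomological smoothness of \cite{IW} to a geometric statement. From that paper we take the tangent bundle of $\MM_\infty$, a vector bundle on the Fargues-Fontaine curve, and the fact that it is positive away from the CM points. Newton's method on that curve is used by Fargues and Scholze \cite[\S IV.4]{FS} to prove formal smoothness. The idea that a H\"older condition recovers an imperfect ring from its completed perfection appears in work of Berger and Rozensztajn \cite{BR} on the field of norms.

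We add three steps to these ideas. First, we fiber the space in curves whose tangent bundle is always $\OO(1/h)$, with $h=2n-1$. Second, we run Newton's method in a ring of H\"older elements whose exponent is exactly $1/h$. At this exponent a small perturbation of the linear parametrization of a fiber is still an isometry, so we obtain open immersions. Third, we pass from these charts to coordinates near arbitrary, non-classical, points.

\subsection{Outline of the paper}

In \S\ref{family} we construct the fibration in curves. In \S\ref{holder} we introduce the H\"older norms and solve nonlinear Frobenius equations. Thm.~\ref{structure} is proved in \S\ref{coords}. In \S\ref{models} we return to finite level and prove Thms.~\ref{main} and~\ref{heighttwo}.

\section{The Lubin-Tate space as a family of curves}\label{family}

\subsection{Period rings and vector bundles}\label{rings}

Normalize the absolute value so that $|F^\times|=q^{\mathbf Q}$. Perfectoid $F$-algebras carry their spectral norms. A {\em geometric point} has values in $(F',\OO_{F'})$, where $F'/F$ is complete and algebraically closed.

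Let $R$ be a perfectoid $F$-algebra and let $\varpi\in F$ be a pseudo-uniformizer. On $W_{\OO_K}(R^\circ)[1/\pi,1/[\varpi]]$ put
\[ \Big\|\sum\pi^i[a_i]\Big\|_r=\max_i q^{-i}|a_i|^r. \]
Let $B=B(R)$ be the completion for $\max(\|\cdot\|_1,\|\cdot\|_q)$, and let $B'=B'(R)$ be the completion for $\|\cdot\|_1$. We write $\|\cdot\|$ for both norms. Restriction and the $q$-Frobenius $\varphi$ are contractive $K$-algebra maps $B\to B'$. For $f\in B$, the function $x\mapsto\|f(x)\|$ on the Berkovich spectrum of $R$ is continuous, with maximum $\|f\|$. A vector bundle on the Fargues-Fontaine curve of $R$ is a finite projective $B$-module together with an isomorphism between its two pullbacks to $B'$.

Given $d\geq 1$, extend the standard basis $e_0,\dots,e_{d-1}$ of $K^d$ by $e_{k+d}=\pi e_k$, and define $A_de_k=e_{k+1}$. The bundle $\OO(1/d)$ has sections $\{u\in B^d:\varphi u=A_du\}$. We use the following facts from \cite{FF,KL} and \cite[\S II.2]{FS}.
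\begin{enumerate}
\item[(V1)] The map $\lambda_d(w)=\sum_{k\in\Z}[w^{q^{-k}}]e_k$ is a bijection $R^{\circ\circ}\to H^0(\OO(1/d))$. It is additive for a formal group law on $R^{\circ\circ}$ defined over $\FF_q$.
\item[(V2)] At a geometric point, every bundle is a sum of stable bundles $\OO(\alpha)$, $\alpha\in\mathbf Q$. One has $H^0(\OO)=K$ and $H^1(\OO)=0$. In families, the pro-\'etale sheaves attached to these two groups are $\underline K$ and $0$.
\item[(V3)] In a family of bundles, the locus where the fiber is $\OO(1/d)$ is open. Over this locus the family is pro-\'etale locally isomorphic to $\OO(1/d)$.
\end{enumerate}

Throughout the paper we put
\[ h=2n-1,\qquad \theta=q^{-1/h},\qquad A=A_h,\qquad \lambda=\lambda_h. \]
Give $B^h$ and $B'^h$ the norm $\|\sum_{k=0}^{h-1}f_ke_k\|=\max\theta^k\|f_k\|$, so that $\|Au\|=\theta\|u\|$. The maximal order $\OO_{D_h}$ in $\End\OO(1/h)$ is generated by $A$ and by diagonal matrices with Teichm\"uller entries. Hence $\OO_{D_h}^\times$ acts on $B^h$ by isometries. Define
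\[ \mu(x)=\max_{k\in\Z}\theta^kx^{q^{-k}}\qquad(0\leq x<1). \]
This is an increasing homeomorphism $[0,1)\to[0,\infty)$, and $\mu(x^q)=\theta\mu(x)$. The difference of $w$ and $w'$ in a formal group is a unit multiple of $w-w'$. So (V1) gives
\begin{equation}\label{isometry}
\|\lambda(w)-\lambda(w')\|=\mu(|w-w'|).
\end{equation}

\subsection{The determinant equation}

Let $\EE=\OO(1/n)$, so that $\End\EE=D$, and let $\LL=\det\EE\cong\OO(1)$. Let $\DD$ be the open unit disc over $F$. By (V1), the functor of sections of $\EE$ is $\HH=\DD^{\perf}$. Weinstein's Cartesian diagram (\cite{W}; see also \cite[\S6.4]{SW} and \cite[\S2]{BW}) identifies the tilt of $\MM_\infty$ with
\[ M=\{X=(X_1,\dots,X_n)\in\HH^n:X_1\wedge\dots\wedge X_n=t\}, \]
where $t$ is a fixed nonzero section of $\LL$ over $F$. At a geometric point, $X$ is an injection $\OO^n\to\EE$ with cokernel of length one. The endomorphism algebra of the corresponding formal module is the algebra of pairs $(g,d)\in M_n(K)\times D$ with $Xg=dX$.

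Let $\omega_i\colon\EE\to\LL$ be the partial derivative of $X_1\wedge\dots\wedge X_n$ with respect to $X_i$. Thus $\omega_i(X_j)=\delta_{ij}t$. The map $\omega_n$ depends only on $X_1,\dots,X_{n-1}$.

\begin{lemma}\label{torsor}
Over the open subset $\{\omega_n\neq 0\}$ of $\HH^{n-1}$, the sequence $0\to\OO^{n-1}\to\EE\to\LL\to 0$ given by $(X_1,\dots,X_{n-1})$ and $\omega_n$ is exact. The space $M$ is a pro-\'etale $\underline K^{n-1}$-torsor over this subset.
\end{lemma}

\begin{proof}
Exactness may be checked at geometric points. The image of $\omega_n$ is a quotient of $\EE$, so it has positive degree and equals $\LL$. The map $\OO^{n-1}\to\ker\omega_n$ is then an injection between bundles of the same rank and degree, hence an isomorphism. The space $M$ parametrizes lifts of $t$ to $\EE$, and these form a torsor by (V2).
\end{proof}

For a map $\omega\colon\EE\to\LL$ at a geometric point, let $\Lambda(\omega)$ be the kernel of $\omega^*\colon\Ext^1(\LL,\OO)\to\Ext^1(\EE,\OO)$. The next lemma is a form of the positivity criterion of \cite{IW}.

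\begin{lemma}\label{CM}
At a geometric point of $M$ we have $\dim_K\Lambda(\omega_n)=n-1$. The point is non-CM if and only if $\bigcap_i\Lambda(\omega_i)=0$.
\end{lemma}

\begin{proof}
The cokernels of $X\colon\OO^n\to\EE$ and $t\colon\OO\to\LL$ are both isomorphic to the residue field $C'$ at the zero of $t$. Apply $\Hom(-,\OO)$ to the two resulting exact sequences. We get
\[ \Ext^1(\LL,\OO)\cong C'/K,\qquad \Ext^1(\EE,\OO)\cong C'/W,\qquad W=\textstyle\bigoplus_iK\eta_i. \]
Here $(\eta_i)\in C'^n\cong\Ext^1(C',\OO^n)$ is the class of the extension $\EE$. The composite $\omega_iX$ is $t$ times the $i$th projection, so $\omega_i^*$ is multiplication by $\eta_i$. Hence $\Lambda(\omega_i)=\eta_i^{-1}W/K$, and
\[ \textstyle\bigcap_i\Lambda(\omega_i)=\{\xi\in C':\xi W\subset W\}/K. \]
Finally, $g\in M_n(K)$ extends to an endomorphism of $\EE$ exactly when $g\eta=\xi\eta$ for some $\xi\in C'$.
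\end{proof}

\subsection{A fibration in curves}

Given $\sigma\in\GL_{n-1}(D)$, introduce coordinates on $\HH^n$ by
\[ (X_1,\dots,X_{n-1})=\sigma(s,v^{(1)}),\qquad v=(v^{(1)},X_n),\qquad s\in S:=\HH^{n-2},\quad v\in\HH^2. \]
We regard $M$ as a family over $S$. The derivative of the determinant with respect to $v$ is a map $(\omega',\omega_n)\colon\EE^2\to\LL$. Here $\omega'=\sum_{i<n}\omega_id_i$, where $(d_i)$ is the last column of $\sigma$. By Lemma~\ref{torsor} this map is surjective, and its kernel $\TT$ is an extension of $\EE$ by $\OO^{n-1}$. So $\TT$ has rank $h$, degree $1$ and nonnegative slopes. At a geometric point,
\[ \Hom(\TT,\OO)=\Lambda(\omega')\cap\Lambda(\omega_n), \]
and by (V2) this group vanishes exactly when $\TT\cong\OO(1/h)$.

Let $M_\sigma\subset M$ be the locus where this happens. It is open by (V3). Translating $X_n$ by a $K$-linear combination of the other $X_i$ changes $\omega'$ by an element of $\omega_nD$. Hence $M_\sigma$ is the preimage of an open subset of $\HH^{n-1}$.

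\begin{prop}\label{cover}
The non-CM locus of $M$ is the union of the $M_\sigma$. For $n=2$ it equals $M_1$.
\end{prop}

\begin{proof}
By Lemma~\ref{CM}, no $M_\sigma$ contains a CM point, and the claim for $n=2$ holds. Fix a non-CM geometric point. Choose $\omega'\in\sum_{i<n}\omega_iD$ so that the restriction of $\omega'^*$ to $\Lambda(\omega_n)$ has the largest possible rank. Suppose that its kernel contains some $\xi\neq 0$.

Take any $\omega''\in\sum_{i<n}\omega_iD$. If $\omega''^*\xi$ were not in $\omega'^*\Lambda(\omega_n)$, then $\omega'+a\omega''$ would have larger rank for small nonzero $a\in K$. So the set of all $\omega''^*\xi$ lies in a $K$-vector space of dimension less than $n$. But this set is a $D$-subspace of $\Ext^1(\EE,\OO)$, and it is nonzero by Lemma~\ref{CM}. Its dimension is therefore at least $n^2$, a contradiction.

Thus $\Lambda(\omega')\cap\Lambda(\omega_n)=0$. The column $(d_i)$ defining $\omega'$ is nonzero, so it is the last column of some $\sigma$.
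\end{proof}

The sequence defining $\TT$ identifies $\det\TT$ with $\LL$. Fix an isomorphism $\LL\cong\det\OO(1/h)$. A {\em frame} is an isomorphism $\OO(1/h)\to\TT$ whose determinant lies in $\OO_K^\times$. By (V3), frames form a pro-\'etale $\OO_{D_h}^\times$-torsor over $M_\sigma$.

\section{H\"older elements of period rings}\label{holder}

\subsection{The H\"older norm}

Let $Y$ be a smooth affinoid over $F$, and let $B$ and $B'$ be the period rings of $Y^{\perf}$. For $j\in\Z$, let $Y^{(j)}$ be the smooth affinoid with coordinate ring $\OO(Y)^{1/q^j}$. It has the same perfection as $Y$.

\begin{defn}
An {\em atom of level} $k\geq 0$ is an element $c[a]$ with $c\in K$ and $a\in\OO(Y^{(k)})$. For $f$ in $B$ or $B'$, put
\[ \|f\|_Y=\inf\ \sup_i\theta^{-k_i}\|f_i\|. \]
The infimum is over all ways of writing $f$ as a convergent sum of atoms $f_i$ of levels $k_i$. Let $B_Y$ and $B'_Y$ be the sets of elements with $\|f\|_Y<\infty$. An element is {\em approximable} if it is a $\|\cdot\|_Y$-limit of finite sums of atoms.
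\end{defn}

The product of atoms of levels $k$ and $k'$ is an atom of level $\max(k,k')$. Hence $B_Y$ and $B'_Y$ are Banach algebras, and the approximable elements form closed subalgebras. Restriction, $\varphi$, and pullback along maps of affinoids are contractive and preserve approximability. We have $\|f\|\leq\|f\|_{Y^{(j+1)}}\leq\|f\|_{Y^{(j)}}$. The norms $\|\cdot\|_{Y^{(j)}}$ are all equivalent to each other.

Elements of $B(F)$ are approximable, since they are sums of atoms of level $0$. So are the entries of $\lambda_n(a)$ for $a\in\OO(Y)^{\circ\circ}$, because $q^{-1/n}<\theta$.

\begin{lemma}\label{shift}
If $f$ is approximable, then $\|f\|_{Y^{(j)}}\to\|f\|$ as $j\to\infty$.
\end{lemma}

\begin{proof}
The norms decrease with $j$, so it suffices to treat a finite sum of atoms. After multiplying by powers of $\pi$ and $[\varpi]$, we may assume that $f\in W_{\OO_K}(\OO(Y^{(k)})^\circ)$ for some $k\geq 0$. In the Teichm\"uller expansion $f=\sum_{i\geq 0}\pi^i[a_i]$, the $i$th term is then an atom of level $k+i$. Its norm is at most $\min(q^{-i},\|f\|)$. Therefore
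\[ \|f\|_{Y^{(j)}}\leq\sup_i\theta^{-\max(0,k+i-j)}\min(q^{-i},\|f\|). \]
Since $q^{-1}<\theta$, the right side is at most $\|f\|$ for large $j$.
\end{proof}

For two points $y,y'$ of $Y$ with values in a perfectoid algebra, put $\dist(y,y')=\sup_{g\in\OO(Y)^\circ}|g(y)-g(y')|$.

\begin{lemma}\label{lipschitz}
If $f\in B_Y$ and $x=\dist(y,y')<1$, then $\|f(y)-f(y')\|\leq\|f\|_Y\,\mu(x)$.
\end{lemma}

\begin{proof}
One has $[a]-[b]=\sum_{i\geq 0}\pi^i[P_i(a,b)^{q^{-i}}]$, where $P_i$ is a homogeneous polynomial of degree $q^i$ divisible by $a-b$. If $a\in\OO(Y^{(k)})$, then $|a(y)-a(y')|\leq|a|x^{q^{-k}}$. So for $r\geq 1$,
\[ \|[a(y)]-[a(y')]\|_r\leq|a|^r\max_{i\geq 0}q^{-i}x^{q^{-k-i}}\leq|a|^r\theta^{-k}\mu(x). \]
Now sum over atoms.
\end{proof}

\subsection{Frobenius equations}

The weight $\theta^{-k}$ was chosen so that the following linear problem can be solved with no loss of regularity.

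\begin{lemma}\label{linear}
For any perfectoid $R$ and any $b\in B'(R)^h$, there is $u\in B(R)^h$ with $\varphi u-Au=b$ and $\|u\|\leq\theta^{-3}\|b\|$. The same holds for $B'_Y$, $B_Y$ and the norm $\|\cdot\|_Y$.
\end{lemma}

\begin{proof}
In either norm, $b$ is a convergent sum of terms $[a]\xi$, with $\xi\in K^h$, whose norms exceed that of $b$ by as little as we wish. So it suffices to treat $b=[a]\xi$, with the constant $\theta^{-2}$. Put
\[ u=\sum_{j\geq 1}[a^{q^{-j}}]A^{j-1}\xi\quad\text{if }|a|\geq\theta,\qquad
u=-\sum_{j\geq 0}[a^{q^j}]A^{-j-1}\xi\quad\text{if }|a|<\theta. \]
In both cases $\varphi u-Au$ telescopes to $b$. In the first sum, the $j$th term has norm at most $\theta^{j-1}\max(1,|a|)\|\xi\|\leq\theta^{j-2}\|b\|$, and its level exceeds that of $b$ by $j$. In the second, the $j$th term has norm at most $\theta^{q^j-j-2}\|b\|\leq\theta^{-1}\|b\|$, and its level is that of $b$. Both sums converge and satisfy both estimates.
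\end{proof}

Fix $\rho\in|F^\times|$ with $\rho<1$ and $\mu(\rho)\leq 1$, and put $\kappa=\mu(\rho^q)<1$. Let $\overline\BB$ be the closed disc $|w|\leq\rho$ over $F$, and let $\BB$ be the open disc $|w|<\rho^q$. For power series in $u=(u_0,\dots,u_{h-1})$, convergence and Gauss norms refer to the unit ball $\|u\|\leq 1$. A series of Gauss norm at most $\epsilon$ is bounded by $\epsilon$ and is $\epsilon$-Lipschitz on that ball, over any Banach algebra to which its coefficients map contractively.

\begin{prop}\label{nonlinear}
Let $Q$ be an $h$-tuple of convergent power series over $B'_Y$, with Gauss norm at most $\epsilon<\theta^4\kappa$. There is $\mathbf u=\lambda(w)+\delta$ in the unit ball of $B_{Y\times\overline\BB}^h$ such that the following hold for every perfectoid $R$ and every $y\in Y(R)$.
\begin{enumerate}
\item For $w,w'\in\BB(R)$ we have $\|\delta(y,w)\|\leq\theta^{-3}\epsilon$ and
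\[ \|\delta(y,w)-\delta(y,w')\|\leq\theta^{-4}\epsilon\,\mu(|w-w'|). \]
\item The map $w\mapsto\mathbf u(y,w)$ is a bijection from $\BB(R)$ onto
\[ \{u\in B(R)^h:\ \|u\|<\kappa,\ \ \varphi u=Au+Q_y(u)\}. \]
\end{enumerate}
\end{prop}

\begin{proof}
We first work with the norm $\|\cdot\|_{Y\times\overline\BB}$. The element $\mathbf u_0=\lambda(w)$ has norm at most $1$. Indeed its $k$th term has level $k$ and size at most $\theta^k$ if $k\geq 0$, and it has level $0$ and size at most $\mu(\rho)$ if $k<0$.

Given $\mathbf u_i$, put $b_i=A\mathbf u_i+Q(\mathbf u_i)-\varphi\mathbf u_i$. Obtain $\mathbf u_{i+1}$ by adding to $\mathbf u_i$ the solution for $b_i$ provided by Lemma~\ref{linear}. Then $b_0=Q(\mathbf u_0)$ and $b_{i+1}=Q(\mathbf u_{i+1})-Q(\mathbf u_i)$, so $b_i$ has norm at most $\epsilon(\theta^{-3}\epsilon)^i$. The limit $\mathbf u$ solves the equation, and $\|\delta\|_{Y\times\overline\BB}\leq\theta^{-3}\epsilon$.

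The distance from $(y,w)$ to $(y,w')$ is $|w-w'|/\rho$. For $w,w'\in\BB(R)$ this is at most $|w-w'|^{1/q}$. So Lemma~\ref{lipschitz} gives (1). By \eqref{isometry} we then have $\|\mathbf u(y,w)-\mathbf u(y,w')\|=\mu(|w-w'|)$. Hence the map in (2) is well defined and injective.

For surjectivity, let $u$ be a solution with $\|u\|<\kappa$. Take $w\in\BB(R)$ and put $\Delta=u-\mathbf u(y,w)$. Then $\|\varphi\Delta-A\Delta\|\leq\epsilon\|\Delta\|$. By Lemma~\ref{linear} and (V1), there is $w_1$ with $\|\Delta-\lambda(w_1)\|\leq\theta^{-3}\epsilon\|\Delta\|$. In particular $\mu(|w_1|)=\|\Delta\|<\kappa$. Replace $w$ by its sum with $w_1$ in the formal group. By (1), this multiplies $\|\Delta\|$ by at most $\theta^{-4}\epsilon<1$. Iterating gives a Cauchy sequence in $\BB(R)$ whose limit maps to $u$.
\end{proof}

\subsection{Recognizing analytic functions}

Let $S'$ be a perfectoid space over $F$, and let $W$ be \'etale over the relative affine line $\Aff^1_{S'}$, with coordinate $T$. We call $W$ a {\em relative curve}. Its perfection $W^{\perf}$ is obtained by adjoining $T^{1/p^\infty}$. Locally we have
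\begin{equation}\label{decomp}
\OO(W^{\perf})=\widehat{\bigoplus}_{\alpha\in\Z[1/p]\cap[0,1)}\OO(W)\,T^\alpha.
\end{equation}
We use the Jacobian criterion for such spaces \cite[\S IV.4.1]{FS}. If $g\in\OO(W)$, then $g\colon W\to\Aff^1_{S'}$ is \'etale wherever $\partial g/\partial T\neq 0$. At those points the zero locus of $g$ is \'etale over $S'$.

\begin{lemma}\label{analytic}
Let $f\in\OO(W^{\perf})$. Suppose that for every rational point $y$ of every geometric fiber we have $|f(y')-f(y)|=O(|T(y')-T(y)|)$ as $y'\to y$ in that fiber. Then $f\in\OO(W)$.
\end{lemma}

\begin{proof}
We must show that the components of $f$ in \eqref{decomp} with $\alpha\neq 0$ vanish. This can be checked on small discs in geometric fibers. So let $f=\sum a_\alpha x^\alpha$ be a function on a perfected closed disc, with $\alpha\in\Z[1/p]_{\geq 0}$. Fix $i\geq 1$, and let $\alpha_{-i}$ be the digit of $p^{-i}$ in the base $p$ expansion of $\alpha$. For a rational point $\xi$, the coefficient of $\varepsilon^{p^{-i}}$ in $f(\xi+\varepsilon)$ is
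\[ c(\xi)=\sum_\alpha\alpha_{-i}\,a_\alpha\,\xi^{\alpha-p^{-i}}. \]
By hypothesis $|c(\xi)|r^{p^{-i}}=O(r)$ as $r\to 0$. Thus $c$ vanishes identically, for every $i$. So $a_\alpha=0$ unless $\alpha$ is an integer.
\end{proof}

\section{Coordinates at infinite level}\label{coords}

In this section we fix $\sigma$ and an arbitrary point $z_0$ of the adic space $M_\sigma$.

\subsection{Distance along the fibers}

We view $v$ as an element of $B^{2n}$ satisfying $\varphi v=\mathsf Av$, where $\mathsf A=A_n\oplus A_n$. The equation of $M$ is $f(v)=0$, where $f=X_1\wedge\dots\wedge X_n-t$ is a polynomial in the entries of $v$. Its coefficients are polynomials over $B(F)$ in the entries of $s$. If $f^\varphi$ is obtained by applying $\varphi$ to the coefficients, then over $B'$ we have
\begin{equation}\label{equivariance}
f^\varphi(\mathsf Av)=\det(A_n)f(v).
\end{equation}
A frame at $z=(s,v)$ is an isomorphism $\Xi\colon B^h\to\ker df_v\subset B^{2n}$ with $\varphi(\Xi)A=\mathsf A\Xi$. Since $df_v$ is surjective, $\Xi$ has a left inverse $\Theta\colon B^{2n}\to B^h$.

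Let $z=(s,v)$ be a geometric point of $M_\sigma$, and let $z'=(s,v')$ be a nearby point of the same geometric fiber. Define $\nu_z(z')$ by
\[ \mu(\nu_z(z'))=\|\Theta(v'-v)\|. \]
As $f(v)=f(v')=0$, the vector $v'-v$ lies within $O(\|v'-v\|^2)$ of the image of $\Xi$. Any two frames differ by an isometry. So the germ of $\nu_z$ at $z$ is independent of $\Xi$ and $\Theta$.

\begin{defn}
A function $g$ on an open subset of $M_\sigma$ is {\em regular} if, at every geometric point $z$, we have $|g(z')-g(z)|=O(\nu_z(z'))$ as $z'\to z$ in the fiber over $S$.
\end{defn}

An \'etale map is a local isomorphism at the rational points of a geometric fiber. So the definition extends to spaces \'etale over $M_\sigma$. Regularity is preserved by \'etale pullback and by the trace along a finite \'etale map.

\subsection{Construction of tubes}

By Lemma~\ref{torsor}, there is an affinoid open $P\subset\DD^{n-1}$ such that $P^{\perf}$ contains the image of $z_0$ under $(s,v^{(1)})$, and the preimage of $P^{\perf}$ in $M$ is a $\underline K^{n-1}$-torsor contained in $M_\sigma$. Since $P$ is quasi-compact, this torsor is induced from a compact open subgroup. After enlarging that subgroup, we obtain an open neighborhood $U\subset M_\sigma$ of $z_0$ which is pro-finite-\'etale over $P^{\perf}$.

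Let $\tilde U\to U$ be the space of frames. Then $\tilde U=\varprojlim Y_i^{\perf}$, where the $Y_i$ are finite \'etale over $P$ and the transition maps are surjective. Finite sums of atoms coming from the $Y_i$ are therefore dense in $B(\tilde U)$. Let $(s,v_0)$ and $\Xi$ be the universal point and frame over $\tilde U$. Fix a left inverse $\Theta$ of $\Xi$ over $B(\tilde U)$.

For two points in the same fiber over $S$, their difference will mean the difference of their $v$-coordinates.

\begin{prop}\label{tubes}
There are an affinoid $Y=Y_i^{(j)}$, an integer $N$, and a morphism $\Phi\colon(Y\times\BB)^{\perf}\to U$ over $S$ with the following properties.
\begin{enumerate}
\item[(a)] The map $(y,w)\mapsto(y,\Phi(y,w))$ is an open immersion into $Y^{\perf}\times_SU$.
\item[(b)] Every geometric point of $U$ has the form $\Phi(y,w)$ with $|w|\leq\rho^{q^2}$.
\item[(c)] There is a constant $c_1$ with $\|\Phi(y,w)-\Phi(y',w)\|\leq c_1\mu(\dist(y,y'))$ for all $y,y'$ in the same fiber with $\dist(y,y')<1$.
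\item[(d)] For any lift $\tilde z\in\tilde U$ of a geometric point $\Phi(y,w)$, and any $w'$,
\[ \|\Theta(\tilde z)(\Phi(y,w')-\Phi(y,w))\|=q^{-N}\mu(|w'-w|). \]
\item[(e)] Let $(y,w)$ be a geometric point with values in $F'$, and let $F'^+\subset\OO_{F'}$ be an open valuation subring containing $\OO_F$. If $\Phi(y,w)$ extends to an $(F',F'^+)$-point of $U$, then $y$ extends to an $(F',F'^+)$-point of $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $N$ large. The implied constants below do not depend on $N$.

{\em Step 1: solving the determinant equation.} The matrix $J_0=(\Theta,df_{v_0})$ is invertible, and $J_0^{-1}(u,0)=\Xi u$. Approximate $v_0$, $\Theta$ and $J_0^{-1}$ to within $q^{-2N}$ by finite sums of atoms on some $Y=Y_i$. Call the first two approximations $v_1$ and $\Theta_1$, and put $J=(\Theta_1,df_{v_1})$.

The coefficients of $f$ are approximable, because $s$ is obtained by applying $\lambda_n$ to functions on $P$. By Lemma~\ref{shift} and a Neumann series, $J$ is invertible and $J^{-1}$ is approximable. Write $f(v_1+x)=f(v_1)+df_{v_1}(x)+f_2(x)$. The system
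\begin{equation}\label{system}
f(v)=0,\qquad \Theta_1(v-v_1)=\pi^Nu
\end{equation}
is equivalent to the following fixed point equation for $x=v-v_1$:
\[ x=J^{-1}\big(\pi^Nu,\,-f(v_1)-f_2(x)\big). \]
We have $f(v_1)=O(q^{-2N})$. For $\|u\|\leq 1$, the right side is a contraction of a ball $\|x\|<r_0$, with $r_0$ independent of $N$. So \eqref{system} has a unique solution in this ball, and the solution is a convergent power series
\begin{equation}\label{Psi}
v=\Psi(u)=v_1+\pi^N\Xi u+O(q^{-2N}).
\end{equation}
The error is measured by the Gauss norm over $B(\tilde U)$.

The fixed point equation has finitely many coefficients, and all of them are approximable. Replace $Y$ by $Y^{(j)}$, so that their H\"older norms are at most twice their ordinary norms (Lemma~\ref{shift}). The same contraction argument then shows that $\Psi$ is a convergent series over $B_Y$ with approximable coefficients.

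{\em Step 2: the Frobenius equation.} Let $v=\Psi(u)$. By \eqref{equivariance}, both $\varphi v$ and $\mathsf Av$ are zeros of $f^\varphi$. Both lie within $O(q^{-N})$ of $\varphi v_1$. The map $(\varphi(\Theta_1),f^\varphi)$ is injective on a ball of fixed radius around $\varphi v_1$. So $\varphi v=\mathsf Av$ if and only if
\[ \varphi u=\pi^{-N}\varphi(\Theta_1)\big(\mathsf A\Psi(u)-\varphi v_1\big)=:Au+Q(u). \]
We have $\varphi v_0=\mathsf Av_0$ and $\varphi(\Theta)\mathsf A\Xi=A$. Hence \eqref{Psi} shows that $Q$ has Gauss norm $O(q^{-N})$. The series $Q$ converges over $B'_Y$ and has approximable coefficients. After increasing $j$, its Gauss norm over $B'_Y$ is therefore also $O(q^{-N})$.

Apply Prop.~\ref{nonlinear} and put
\[ \Phi(y,w)=\big(s(y),\Psi_y(\mathbf u(y,w))\big)\in M. \]
Part (2) of that proposition identifies the functor of points of $(Y\times\BB)^{\perf}$ with that of the open subspace
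\[ \{\|v-v_1\|<r_0,\ \ \|\pi^{-N}\Theta_1(v-v_1)\|<\kappa\}\subset Y^{\perf}\times_SM. \]

{\em Step 3: the five properties.} A point $y$ with values in an algebraically closed field lifts to a point $\tilde y$ of $\tilde U$. By \eqref{Psi}, $\Phi(y,w)$ lies within $O(q^{-N})$ of the image of $\tilde y$ in $U$.

A quasi-compact open subset of $M$ or of $\HH^{n-1}$ is defined by finitely many rational inequalities between uniformly continuous functions. So its set of $(F',F'^+)$-points is stable under all perturbations below a fixed size. Applying this to $U$ shows that $\Phi$ lands in $U$, which completes (a). Applying it to $P^{\perf}$ gives (e), since $Y^{\perf}$ is finite over $P^{\perf}$.

Given a geometric point of $U$, lift it to $\tilde U$ and let $y$ be the image of the lift. The coordinate $u=\pi^{-N}\Theta_1(v_0-v_1)$ of the given point is $O(q^{-N})$. So its parameter $w$ satisfies $\mu(|w|)=O(q^{-N})$, which gives (b). The entries of $\Psi(\mathbf u)$ lie in $B_{Y\times\overline\BB}$, so (c) follows from Lemma~\ref{lipschitz}.

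For (d), combine \eqref{Psi} with Prop.~\ref{nonlinear}(1):
\[ \Phi(y,w')-\Phi(y,w)=\pi^N\Xi(\tilde y)\big(\lambda(w')-\lambda(w)\big)+O(q^{-2N})\,\mu(|w'-w|). \]
It remains to see that $\Theta(\tilde z)\Xi(\tilde y)$ is an isometry. Its distance from $\OO_{D_h}^\times$ in the operator norm is a continuous function of $(\tilde z,\tilde y)$ on the compact Berkovich space of $\tilde U\times\tilde U$. This function vanishes when $\tilde z$ and $\tilde y$ have the same image in $U$. It is therefore less than $1$ whenever their images are close enough, and this is the case for large $N$.
\end{proof}

\subsection{A finite \'etale covering}

Let $T$ be the last coordinate of the \'etale map $Y\to(\DD^{n-1})^{(j)}$. Put
\[ Z=\big(Y\times\{|w|\leq\rho^{q^2}\}\big)^{\perf}. \]
By (a), $Z$ is an open subset of $Y^{\perf}\times_SU$. So $\Phi\colon Z\to U$ is the perfection of a relative curve over $U$, with coordinate $T$. We write $\partial$ for the derivative with respect to $T$ on this relative curve.

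\begin{lemma}\label{wanalytic}
There is an integer $c\geq 0$ such that $w^{q^c}$ is a function on the relative curve itself, and not only on its perfection $Z$.
\end{lemma}

\begin{proof}
Suppose that $\Phi(y,w)=\Phi(y',w')$, with $y'$ close to $y$. By (d) and (c),
\begin{align*}
\mu(|w-w'|)&\leq q^N\|\Theta\|\,\|\Phi(y,w')-\Phi(y',w')\|\\
&\leq q^N\|\Theta\|\,c_1\,\mu(\dist(y,y')).
\end{align*}
Choose $c$ with $\theta^cq^N\|\Theta\|c_1\leq 1$. Then $|w-w'|^{q^c}\leq\dist(y,y')$. In a fiber we have $\dist(y,y')=O(|T(y')-T(y)|)$ as $y'\to y$. Now apply Lemma~\ref{analytic}.
\end{proof}

\begin{prop}\label{covering}
There are an open neighborhood $U'\subset U$ of $z_0$, an open subset $V\subset Y^{\perf}$, and a finite \'etale surjection $\phi\colon V\to U'$ over $S$ with the following property. Put $\tau=T^{q^{hN-c}}$. For each geometric point $y$ of $V$ there is $\gamma>0$ such that
\begin{equation}\label{twosided}
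\nu_{\phi(y)}(\phi(y'))=\gamma\,|\tau(y')-\tau(y)|
\end{equation}
for all $y'$ near $y$ in the fiber over $S$.
\end{prop}

\begin{proof}
Let $\bar z$ be a geometric point over the rank one generization of $z_0$. The fiber $Z_{\bar z}$ is the perfection of a smooth affinoid curve, and it is nonempty by (b). We will slice $Z$ by a function
\[ g=w^{q^c}-a_0-a_1T, \]
where $a_0,a_1\in F$ are small enough that $|a_0+a_1T|<\rho^{q^{c+2}}$ on $Y$.

For all but finitely many $a_1$, the function $\partial(w^{q^c})-a_1$ has only finitely many zeros on $Z_{\bar z}$. Fix such an $a_1$. Choose $a_0$ different from the values of $w^{q^c}-a_1T$ at these zeros. Then all zeros of $g$ on $Z_{\bar z}$ are simple.

The zero locus of $g$ in $Z$ projects isomorphically onto $Y^{\perf}$. Restricting $\Phi$ to it gives
\[ \phi\colon Y^{\perf}\to U,\qquad \phi(y)=\Phi\big(y,(a_0+a_1T(y))^{1/q^c}\big). \]

Let $\Delta$ be the perfected closed disc of radius $\rho^{q^{c+2}}$. We claim that the map of affinoids $(\Phi,g)\colon Z\to U\times\Delta$ is proper. In the valuative criterion, the point $y$ extends by (e), and then $w$ extends because $w^{q^c}=g+a_0+a_1T$. This proves the claim. Hence $\phi$ is proper. Also $g\colon Z_{\bar z}\to\Delta$ is the perfection of a proper map of affinoid curves. Such a map is finite and, as $Z_{\bar z}$ is nonempty, surjective. So $\bar z$ lies in the image of $\phi$.

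By the Jacobian criterion, $\phi$ is \'etale away from the closed set $\{\partial g=0\}$. The image of this set is closed and stable under generization. It does not contain $\bar z$, so it does not contain $z_0$. Over a neighborhood $U'$ of $z_0$, the map $\phi$ is thus proper and \'etale, hence finite \'etale. Its degree at $z_0$ is positive, so it is surjective after shrinking $U'$. Put $V=\phi^{-1}(U')$.

Let $z=\phi(y)$. For $y'$ near $y$ the pair $(y',z)$ lies in $Z$. Thus $z=\Phi(y',w_1)$ and $\phi(y')=\Phi(y',w_2)$, where $(w_1-w_2)^{q^c}=g(y',z)$. Since $q^{-N}=\theta^{hN}$, property (d) gives
\[ \nu_z(\phi(y'))=|w_1-w_2|^{q^{hN}}=|g(y',z)|^{q^{hN-c}}. \]
The function $g(\cdot,z)$ has a simple zero at $y$, and \eqref{twosided} follows.
\end{proof}

\subsection{Proof of Thm.~\ref{structure}}\label{proofstructure}

The map $(s,\tau)$ makes $V$ the perfection of a relative curve over $S$. By \eqref{twosided} and Lemma~\ref{analytic}, the regular functions on open subsets of $V$ are exactly the functions on this relative curve. In particular every $b\in\OO(Y^{(c-hN)})$ is regular. Its trace $\tau_0=\operatorname{Tr}_\phi(b)$ is then a regular function on $U'$.

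Let $y_1,\dots,y_e$ be the points over $\bar z$. In the geometric fiber over $S$, let $\psi_i$ be the local inverse of $\phi$ that sends $\bar z$ to $y_i$, and put $\tau_i=\tau\circ\psi_i$. By \eqref{twosided} and Lemma~\ref{analytic}, each $\tau_i$ is an analytic function of $\tau_1$, with derivative $\beta_i\neq 0$ at $\bar z$. Hence
\[ \frac{d\tau_0}{d\tau_1}(\bar z)=\sum_{i=1}^e\beta_i\frac{\partial b}{\partial\tau}(y_i). \]
The $y_i$ are distinct points of a smooth affinoid curve over the field $F'$ of $\bar z$. So $\OO(Y^{(c-hN)})\otimes_FF'$ surjects onto the first-order jets at these points. We may therefore choose $b$ so that the sum is nonzero.

Then $\partial(\phi^*\tau_0)/\partial\tau$ is nonzero at every point over $z_0$. After shrinking $U'$, it is invertible on $V$. By the Jacobian criterion, $(s,\tau_0)\circ\phi$ is \'etale. Since $\phi$ is a finite \'etale surjection, the map
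\[ (s,\tau_0)\colon U'\to S\times\Aff^{1,\perf}\subset\Aff^{n-1,\perf} \]
is \'etale \cite[\S11]{Sch}. Perfection does not change the \'etale site, so $U'$ is locally the perfection of a smooth affinoid. By Prop.~\ref{cover}, the sets $U'$ cover the non-CM locus. Rescaling $\tau_0$ and untilting gives the theorem. \qed

\begin{rmk}\label{global}
The map $(s,\tau_0)$ makes $U'$ the perfection of a relative curve whose functions are exactly the regular functions. If $n=2$, then $S$ is a point, and these curves glue to a smooth rigid curve $\YY$ with $\YY^{\perf}=M^{\ncm}$. An element of $(\GL_2(K)\times D^\times)^{\det=\Nrd}$ acts on $\EE^2$ with determinant $1$ and preserves $f$. It therefore preserves frames, the germs $\nu_z$, and regular functions. So this group acts on $\YY$.
\end{rmk}

\section{Semistable models for the tower}\label{models}

We now work over $C$ again. The subscripts $m$ and $\infty$ denote pullback to $\MM_m$ and $\MM_\infty$. The preimage in $\MM_\infty$ of a closed ball in $\MM_0$ is affinoid perfectoid \cite{W}, and each of its rational subsets comes from finite level.

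\subsection{Descent to finite level}

\begin{lemma}\label{descent}
Let $U_\infty$ be a rational subset of the preimage of a closed ball. Let $V_\infty\to U_\infty$ be \'etale, and suppose that $V_\infty^\flat=Y^{\perf}$ for a smooth affinoid $Y$. For large $m$, the space $V_\infty$ is the pullback of an affinoid $V_m$ \'etale over $U_m$. The ring $\OO^+(V_\infty)$ is the completion of $\varinjlim\OO^+(V_m)$.
\end{lemma}

\begin{proof}
Quasi-compact separated \'etale maps descend to finite level \cite[\S\S11, 15]{Sch}. This gives $V_m$, and we must show that it is affinoid for large $m$.

Choose coordinates $T_i$ on $\MM_0$ which identify it with the ball $|T_i-1|<1$. Let a superscript $[k]$, for $k\leq\infty$, denote the effect of adjoining the $p^k$th roots of the $T_i$. The spaces $U_m^{[\infty]}$ and $V_\infty^{[\infty]}$ are affinoid perfectoid. An affinoid \'etale over a limit of affinoid perfectoid spaces comes from an affinoid \'etale over some term \cite[Prop.~6.4]{Sch}. So $V_m^{[\infty]}$ is affinoid perfectoid for large $m$. The expansion in fractional monomials $T^\alpha$, as in \eqref{decomp}, then shows that the union of the rings $\OO(V_m^{[k]})$ with $m,k<\infty$ is dense in $\OO(V_\infty^{[\infty]})$.

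Choose $x_1,\dots,x_r\in\OO^+(V_\infty)$ whose reductions generate the coordinate ring of the reduction of $Y$. The ring $\OO^+(V_\infty^{[\infty]})$ is integral over the $\OO_C$-algebra generated by the $x_i$ and the topologically nilpotent elements. Choose $x_i'\in\OO(V_m^{[k]})$ with $|x_i'-x_i|<1$. These functions define a map from $V_m^{[k]}$ to the closed unit polydisc over $U_m^{[k]}$. It is quasi-compact, separated and quasi-finite. By the integrality just noted, it satisfies the valuative criterion of properness. So it is finite, and $V_m^{[k]}$ is affinoid. Now $V_m$ is a quotient of $V_m^{[k]}$ by a finite group if $K$ has characteristic $0$, and a Frobenius twist of it otherwise. Hence $V_m$ is affinoid.

An \'etale map of affinoids has a presentation by equations with invertible Jacobian \cite[Prop.~1.7.1]{Hu}. Its base change to $U_\infty$ is a presentation of $\OO(V_\infty)$, by the Koszul resolution and the acyclicity of vector bundles on a relative polydisc. So $\varinjlim\OO(V_m)$ is dense in $\OO(V_\infty)$, which gives the last claim.
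\end{proof}

\subsection{Proof of Thm.~\ref{main}}

We begin with (2). This is local on the model, so we may assume that $U_{m_1}$ is affinoid and that the normalizations are the $\Spf\OO^+(U_m)$. By Thm.~\ref{structure}, $U_\infty$ is covered by finitely many rational subsets $W_\alpha$ whose tilts are perfections of smooth affinoids. The reduction of each $W_\alpha$ is the perfection of an affine scheme of finite type. By continuity, some $\Gamma_m$ stabilizes each $W_\alpha$ and acts trivially on its reduction. So for all large $m$ we have $|\gamma x-x|<1$ for $\gamma\in\Gamma_m$ and $x\in\OO^+(U_\infty)$.

We now use the norm argument of \cite{W}. Take $x\in\OO^+(U_{m+1})$, with $m\geq 1$ large. Its norm to $U_m$ has the same reduction as $x^{q^{n^2-1}}$. Hence the finite surjective map of reductions is a universal homeomorphism. This proves (2).

For (1), cover $U_\infty$ by such sets $W_\alpha$, with $W_\alpha^\flat=Y_\alpha^{\perf}$. Temkin's theorem \cite[Cor.~3.3.2]{Te} says that a smooth quasi-compact separated rigid space over $F$ has an \'etale covering by an affinoid with a strictly semistable affine formal model. Apply it to each $Y_\alpha$. Let $Y$ be the disjoint union of the coverings, and let $\hat Y=\Spf\OO^+(Y)$ be its strictly semistable model. The untilt $V_\infty$ of $Y^{\perf}$ is an \'etale covering of $U_\infty$. By Lemma~\ref{descent}, it comes from affinoid \'etale coverings $V_m\to U_m$ for large $m$. Put $\hat V_m=\Spf\OO^+(V_m)$. These are models with finite transition maps, and their limit is $\Spf\OO^+(V_\infty)$.

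The tilt of this limit is the completed perfection of $\hat Y$. Locally $\hat Y$ is \'etale over $\Spf\OO_F\langle T_0,\dots,T_{n-1}\rangle/(T_0\cdots T_r-a)$. Perfection preserves \'etale maps. So does untilting, since a perfectoid ring and its tilt agree modulo a pseudo-uniformizer. Thus the limit is perfectly semistable.

The norm argument applies to the $\hat V_m$ as well. For large $m$, the transition maps between their special fibers are universal homeomorphisms. The limit of these special fibers is the perfection of the special fiber of $\hat Y$, so it is also the perfection of each term. We may thus view all the nearby cycle sheaves on one \'etale site. Cohomology commutes with the limit and with tilting, so
\[ \varinjlim_mR^i\Psi_{\hat V_m}\FF_\ell=R^i\Psi_{\hat Y}\FF_\ell. \]
The transition maps are injective, because $V_{m+1}\to V_m$ has degree a power of $p$. The right side is constructible, so the union stabilizes. Taking $m_0$ large proves (1).

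For (3), recall that a component of a model of $U_m$ determines a rank one point $x_m\in U_m$. The function field of the component is the residue field $k(x_m)$ of the valuation ring at $x_m$. Distinct components give distinct points. Lift $x_m$ to a rank one point $x$ of $|V_\infty|=|Y|$. Then $k(x)$ is finitely generated of transcendence degree $n-1$, and its perfection is a finite extension of the perfection of $k(x_m)$.

Suppose that $x$ does not correspond to a component of $\hat Y$. We claim that $k(x)$ is ruled. The point $x$ corresponds to a component of an admissible blow-up of $\hat Y$. Descend $\hat Y$, this blow-up and this component to a finite extension of $\overline{\FF}_q[[\varpi]]$. There $\hat Y$ has a toric resolution, whose exceptional divisors are ruled. Any further exceptional divisor over a regular excellent scheme is ruled, by Abhyankar's theorem \cite{Ab}. This proves the claim, and it follows that the component attached to $x_m$ is uniruled.

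So every non-uniruled component comes from one of the finitely many points $x$ attached to the components of $\hat Y$. This bounds their number. For each such $x$, the perfections of the fields $k(x_m)$ form an increasing sequence of subfields of finite index in the perfection of $k(x)$. Only finitely many fields occur in such a sequence, which proves (3). \qed

\subsection{The case of height two}

We prove Thm.~\ref{heighttwo}. The curve $\YY$ and its group action were constructed in Rmk.~\ref{global}. We have $|\MM_m^{\ncm}|=|\YY|/\Gamma_m$.

We use the dictionary between models and vertex sets \cite{BPR,ABBR,Du}. A semistable model of a smooth curve corresponds to a locally finite set of type 2 points whose complement is a disjoint union of relatively compact open discs and annuli. Such sets exist. Any larger locally finite set of type 2 points becomes one after we add the branch points of its convex hull. A finite map of curves extends to a finite map of models exactly when one vertex set is the preimage of the other.

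Fix a prime $\ell$ not dividing $p(q^2-1)$. A connected wide open curve of genus $g$ with $e$ ends has $\dim H^1_c(-,\FF_\ell)=2g+e-1$. It is therefore a disc or an annulus exactly when this dimension is at most $1$.

A type 2 point of $\YY$ is the Shilov point of a rational subset of $M$, so its stabilizer in $\Gamma_0$ is open. Start with any semistable vertex set of $\YY$. Take its $\Gamma_0$-saturation, which is still locally finite, and add the branch points. This gives a $\Gamma_0$-stable semistable vertex set.

Let $\Sigma$ be any $\Gamma_0$-stable semistable vertex set, and let $\Sigma_m$ be its image at level $m$. A component $W_m$ of the complement of $\Sigma_m$ is a wide open curve. It is the quotient of the untilt of $W^{\perf}$ by a closed subgroup $H\subset\Gamma_m$, for some component $W$ of $\YY\setminus\Sigma$. Hence
\[ H^1_c(W_m,\FF_\ell)=H^1_c(W,\FF_\ell)^H, \]
and $W_m$ is a disc or an annulus. So the sets $\Sigma_m$ define a tower of semistable models with finite transition maps.

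Conversely, given such a tower, let $\Sigma\subset\YY$ be the common preimage of its vertex sets. It is $\Gamma_0$-stable. It is locally finite, because orbits of type 2 points are finite. A component $W$ of $\YY\setminus\Sigma$ is a wide open curve whose images $W_m$ are discs or annuli. We have $H^1_c(W,\FF_\ell)=\varinjlim H^1_c(W_m,\FF_\ell)$, so $W$ is also a disc or an annulus. The two constructions are inverse to each other.

Finally, take an affine open subset of the model at level zero, with generic fiber $U$. The limit of the tower over it is $\Spf\OO^+(U_\infty)$. The corresponding open subset $Y\subset\YY$ is the generic fiber of an affine open subset of the model defined by $\Sigma$. The tilt of $\OO^+(U_\infty)$ is $\OO^+(Y^{\perf})$, which is the completed perfection of $\OO^+(Y)$. As in the proof of Thm.~\ref{main}, the limit is perfectly semistable. \qed

\end{document}
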